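# A linear upper bound for the root invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the prime 2, Mahowald's root invariant of a class in the stable $k$-stem lies in a stem at least $2k$. The Bredon–Löffler conjecture predicts that for $k>0$ it lies in a stem at most $3k$. We prove that the stem is at most $6k+4$, and at most $(4+o(1))k$. At an arbitrary prime $p$ we prove the bound $(p+1+\frac1{p-1}+o(1))k$; for $p\ge5$ no constant below $p+1$ is possible. We also prove the conjecture itself for all classes of Adams filtration at most $1+\log_2k$.

## 1. Introduction

Fix a prime $p$ and let $S$ be the $p$-complete sphere spectrum. Let $P_{-N}$ be the stunted projective spectrum with cells in dimensions $\ge -N$. For odd $p$ it is formed from $B\Sigma_p$ in place of $\mathbb{RP}^\infty$. Lin [Lin] and Gunawardena [Gu] proved that $S\simeq\lim_N\Sigma P_{-N}$.

For $0\ne\alpha\in\pi_kS$ there is therefore a least $N$ such that $\alpha$ has nonzero image in $\pi_k\Sigma P_{-N}$. This image lifts to the bottom cell. The lifts form the *root invariant* (or *Mahowald invariant*) $R(\alpha)$, a coset in the stem
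$$|R(\alpha)|=k+N-1 .$$

Root invariants are the survivors of the Atiyah–Hirzebruch spectral sequence for $P_{-\infty}$. This is the stable form of the EHP spectral sequence, and its differentials govern the Whitehead products $[\iota_n,\beta]$. Mukai [Mu] computes the orders of these products stem by stem. His tables contain sparse exceptions at $n=2^i-3$, $2^i-5$ and $2^i-7$, for $\beta=\nu$, $\nu^2$ and $\nu^3$. These values converge 2-adically to $-3$, $-5$ and $-7$, the cells on which $\nu,\nu^2,\nu^3$ survive as the root invariants of $\eta,\eta^2,\eta^3$.

The global question behind such calculations is where survivors can lie. At $p=2$, Jones [J] proved that $|R(\alpha)|\ge2k$. The three examples above are expected to be extreme in the other direction.

**Conjecture** (Bredon–Löffler, Mahowald–Ravenel; see [Br], [MR], [BG], [HLSX, Conjecture 1.29]). *If $p=2$ and $k>0$, then $|R(\alpha)|\le3k$.*

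### Previous results

- The case $k=0$ was settled by Landweber [La] and Mahowald–Ravenel [MR]. There $|R(\alpha)|$ is unbounded.
- For $p\ge5$ one has $\beta_i\in R(\alpha_i)$ [MR], [Sa]. The ratio $|\beta_i|/|\alpha_i|$ tends to $p+1$.
- At $p=2$ there are computations in low stems by Behrens [Be], extended by Zhang and Zhang [ZZ] to most classes through the 26-stem.
- Bruner and Greenlees [BG] verified in a range the analogue of the conjecture for Ext over the Steenrod algebra. Bruner [Bru] proved a weakened form of that analogue. Such bounds do not pass to homotopy, since Adams differentials can raise the stem of a root invariant [MR, Theorem 2.9].

To my knowledge, no linear upper bound for $|R(\alpha)|$ was known at any prime.

### New results

**Theorem A.** *Let $p$ be any prime. Let $0\neq\alpha\in\pi_kS$, with $k>0$, have mod $p$ Adams filtration $s$. Then:*

1. $|R(\alpha)|\le \dfrac{p^2}{p-1}\,k+2ps-2$;
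2. $|R(\alpha)|\le \dfrac{p(p+1)}{p-1}\,k+4$;
3. $|R(\alpha)|\le \dfrac{p^2}{p-1}\,k+o(k)$, *where the error term depends only on $p$ and $k$.*

**Theorem B.** *Let $p=2$, and let $\alpha,k,s$ be as above. Then $|R(\alpha)|\le 2k+2^{s-1}$. In particular, the Bredon–Löffler conjecture holds for $\alpha$ if $s\le1+\log_2k$.*

Theorem B shows that in each fixed Adams filtration Jones's lower bound is sharp up to an additive constant. Theorem A has the following immediate consequences. The first uses the equivariant description of $R(\alpha)$ recalled in §8, and the second uses Jones's bound.

**Corollary C.**

1. *Let $\sigma$ be the sign representation of $C_2$. If $k>0$ and $n>5k+4$, the geometric fixed point map $\pi^{C_2}_{k+n\sigma}\to\pi_k$ on stable stems is 2-locally zero.*
2. *In the 2-primary Atiyah–Hirzebruch spectral sequence for $P_{-\infty}$, a class of $\pi_jS$ on the $(-N)$-cell can be nonzero in $E^\infty$ only if $N=j+1$ or $\frac j2+1\le N\le\frac{5j+10}6$.*
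3. *For $p\ge5$,*
$$p+1\ \le\ \limsup_{|\alpha|\to\infty}\frac{|R(\alpha)|}{|\alpha|}\ \le\ p+1+\frac1{p-1}.$$

We do not obtain the conjectured constant 3 for all classes.

### Method

We construct a filtration $A$ of $S$ whose $w$-th layer is a derived symmetric power, with homotopy in degrees at most $2w-2$ for $w\ge1$. We then form an equivariant quotient $Y$ of $A$ whose layers consist exactly of the $p$-th powers. The Tate-valued Frobenius embeds $S/A^{w+1}$ as a summand of the Tate construction on $Y^0/Y^{pw+1}$. Since $Y^0/Y^{pw+1}$ is bounded above, this bounds the root invariant.

Descent through topological Hochschild homology is used to prove the Segal conjecture by Hahn–Wilson [HW1] and by Nikolaus [Ni], who also tensors $\mathbb F_p$ with graphs. Our filtration is modelled on the even filtration of [HRW]. Filtered Frobenius maps are used in [HW2]. The spectrum $Y^0$ is an equivariant relative of Mahowald's Thom spectrum $y(1)$.

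## 2. Conventions

We work with ∞-categories, and all spectra are $p$-local. Put
$$H=H\mathbb F_p,\qquad q=2p-2,\qquad \lambda=p/q\le1,\qquad G=C_p\rtimes\mathbb F_p^\times\subset\Sigma_p .$$
Then $BG\simeq B\Sigma_p$ $p$-locally. For a spectrum $X$ with $G$-action there is a cofibre sequence
$$X_{hG}\xrightarrow{\mathrm{Nm}}X^{hG}\to X^{tG}\xrightarrow{\partial}\Sigma X_{hG},$$
and $X^{tG}=(X^{tC_p})^{h\mathbb F_p^\times}$. Actions are trivial unless stated otherwise.

Let $D=\{n\in\mathbb Z: n\equiv0,1 \bmod q\}$. The group $\pi_nH^{tG}$ is $\mathbb F_p$ for $n\in D$ and zero otherwise. A nonzero element of it is a unit if $p=2$ or $q\mid n$.

**Lemma 2.1.** *If $\alpha\in\pi_kS$ has nonzero image in $\pi_k(\tau_{\le d}S)^{tG}$, then $|R(\alpha)|\le d$.*

*Proof.* For $X$ with trivial action there is a natural equivalence $X^{tG}\simeq\lim_N\Sigma X\otimes P_{-N}$. See [GMa, §16], and take $\mathbb F_p^\times$-invariants for odd $p$.

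Let $X=\tau_{\le d}S$. The fibre of the projection to the $N$-th term is $\lim_{N'}\Sigma X\otimes P_{-N'}^{-N-1}$, whose homotopy lies in degrees $\le d-N$. For $N=d-k+1$ the projection is therefore injective on $\pi_k$. So $\alpha$ is nonzero in $\pi_k\Sigma P_{-N}$, and $|R(\alpha)|\le k+N-1=d$. ∎

**Filtered spectra.** A filtered spectrum is a sequence $\cdots\to X^{w+1}\to X^w\to\cdots$ with $X^w=X^0$ for $w\le0$. It is *complete* if $\lim X^w=0$. We put $\mathrm{gr}^wX=X^w/X^{w+1}$ and $(\Sigma^{d,w}X)^n=\Sigma^dX^{n-w}$. We call $w$ the *weight*. For Day convolution, the functors $X\mapsto X^0$ and $\mathrm{gr}$ are symmetric monoidal and preserve colimits. The Milnor sequence gives:

> **(2.2)** Suppose $X$ is complete and each $\mathrm{gr}^nX$ has finite homotopy groups. If $\pi_j\mathrm{gr}^nX=0$ for all $n\ge w$, then $\pi_jX^w=0$.

**Quotients.** Let $Q$ be a filtered or graded $\mathbb E_\infty$-ring and $x:\Sigma^{d,w}Q\to Q$ a module map, possibly $G$-equivariant. We write $Q/x$ for its cofibre. We write $Q/\!/x$ for the $\mathbb E_1$-$Q$-algebra obtained by attaching one $\mathbb E_1$-cell along $x$. Both constructions commute with colimit-preserving symmetric monoidal functors.

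The algebra $Q/\!/0$ is free on $\Sigma^{d+1,w}Q$. In general $Q/\!/x$ has the increasing James filtration, which begins $Q\to Q/x$ and has layers $\Sigma^{j(d+1),jw}Q$ for $j\ge0$.

## 3. A filtration of the sphere

For a space $X$, let $H^{\otimes X}$ be the tensor of $H$ with $X$ in $\mathbb E_\infty$-rings. Bökstedt's theorem [Bö] states that $\pi_*H^{\otimes S^1}=\mathbb F_p[\mu]$ with $|\mu|=2$.

**Lemma 3.1.** *For finite connected graphs $X$ there is a natural isomorphism $\pi_*H^{\otimes X}\cong\mathrm{Sym}\,H_1(X;\mathbb F_p)$, with $H_1$ placed in degree 2.*

*Proof.* If $X$ is equivalent to a wedge of $r$ circles, then $H^{\otimes X}$ is the $r$-th tensor power of $H^{\otimes S^1}$ over $H$. Its homotopy is $\mathbb F_p[\mu_1,\dots,\mu_r]$.

Send a loop $\gamma:S^1\to X$ to $\gamma_*\mu$. The pinch map $S^1\to S^1\vee S^1$ sends $\mu$ to $\mu_1+\mu_2$, as one sees by collapsing either circle. We thus obtain a natural homomorphism $H_1(X;\mathbb F_p)\to\pi_2H^{\otimes X}$. It takes a basis to $\mu_1,\dots,\mu_r$. ∎

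Regard $[n]=\{0,\dots,n\}$ as a discrete space. The join $[m]*[n]$ is a complete bipartite graph. Define a cosimplicial $\mathbb E_\infty$-ring $E^\bullet$ and a filtered $\mathbb E_\infty$-ring $A$ by
$$E^n=H^{\otimes([n]*[n])},\qquad A^w=\mathrm{Tot}\,\tau_{\ge2w}E^\bullet .$$
Put $B=\mathrm{gr}\,A$, with weight $w$ part $B_w$.

Let $U^n$ be the $\mathbb F_p$-vector space with basis $[n]$, and let $L^n$ be the kernel of the augmentation $U^n\to\mathbb F_p$. The normalized complex of the cosimplicial vector space $U$ is $\mathbb F_p\xrightarrow{\cong}\mathbb F_p$, in degrees 0 and 1. That of $L$ is $\mathbb F_p$ in degree 1.

Put $M=L\otimes L$. Its cohomology is $\mathbb F_p$ in degree 2. Since $H_1([n]*[n];\mathbb F_p)=L^n\otimes L^n$, Lemma 3.1 gives $\pi_*E^\bullet=\mathrm{Sym}\,M$.

**Proposition 3.2.**

1. *$A$ is complete and $A^0\simeq S$.*
2. *$\pi_{2w-c}B_w=H^c(\mathrm{Sym}^wM)$. These groups are finite, and for $w\ge1$ they vanish unless $2\le c\le2w$.*
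3. *$B_w\simeq H$ for $0\le w<p$.*
4. *Every $A^w$ is connective.*

*Proof.* (1) Completeness holds because limits commute. The object $E^\bullet$ is the diagonal of the bicosimplicial ring $H^{\otimes([m]*[n])}$. The graph $[m]*[n]$ consists of $n+1$ cones on $[m]$, glued along $[m]$. So for fixed $m$ we get the Amitsur complex of the multiplication $H^{\otimes(m+1)}\to H$.

This map has 1-connective fibre, so totalizing over $n$ gives $H^{\otimes(m+1)}$. Totalizing over $m$ then gives the $H$-nilpotent completion of the sphere, which is $S$.

(2) The formula follows from $B_w=\mathrm{Tot}\,\Sigma^{2w}H(\mathrm{Sym}^wM)$. The normalized complex of $L^{\otimes2w}$ is finite-dimensional and vanishes above degree $2w$. Normalization is exact, so the same holds for its quotient $\mathrm{Sym}^wM$.

By the Dold–Kan correspondence, $M$ is cosimplicially homotopy equivalent to an object that vanishes in cosimplicial degrees 0 and 1. Functors applied levelwise preserve cosimplicial homotopy equivalences. This gives the vanishing for $c<2$.

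(3) For $w<p$, taking $\Sigma_w$-coinvariants is exact. The cohomology of $M^{\otimes w}$ is $\mathbb F_p$ in degree $2w$, with trivial action.

(4) This follows from (2) and (2.2). ∎

**Definition.** The *weight* $w(\alpha)$ of $\alpha\in\pi_kS$ is the supremum of the $w$ such that $\alpha$ lifts to $\pi_kA^w$.

If $k>0$ then $w(\alpha)\ge1$, since $A^0/A^1=H$. If $\alpha\neq0$ then $w(\alpha)$ is finite, since $\pi_kS=\lim_w\pi_k(A^0/A^w)$.

## 4. The associated graded ring and its $p$-th powers

Consider graded $H$-modules whose weight $w$ part is concentrated in degree $2w$. They form an ordinary category, which $\pi_*$ identifies symmetric monoidally with graded $\mathbb F_p$-vector spaces, without signs.

Hence a cosimplicial commutative $\mathbb F_p$-algebra $C=\bigoplus_{w\ge0}C_w$ with $C_0=\mathbb F_p$ gives a graded $\mathbb E_\infty$-$H$-algebra $|C|$, where $|C|_w=\mathrm{Tot}\,\Sigma^{2w}HC_w$. It is augmented by projection to weight zero. In this notation $B=|\mathrm{Sym}\,M|$.

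We use two standard facts. First, if $C$ is levelwise free over a subalgebra $C'$, then
$$|C|\otimes_{|C'|}H\simeq|C\otimes_{C'}\mathbb F_p| .\tag{4.1}$$
Indeed, $|-|$ preserves tensor products by the Eilenberg–Zilber theorem. In each weight the bar construction is a finite colimit, so it commutes with Tot.

Second, $-\otimes_{|C|}H$ detects equivalences between modules concentrated in weights $\ge0$. One sees this by looking at the lowest weight of the cofibre. We refer to this as Nakayama's lemma.

Write $\overline{\mathrm{Sym}}\,V=\mathrm{Sym}\,V/(v^p:v\in V)$. Let $(\mathrm{Sym}\,M)^p\subset\mathrm{Sym}\,M$ be the subring of $p$-th powers, with the inherited weights. Put
$$B'=|(\mathrm{Sym}\,M)^p|,\qquad K=|\overline{\mathrm{Sym}}\,M|\simeq B\otimes_{B'}H .$$
Then $B'_n=0$ unless $p\mid n$. The $p$-th power map $F$ induces isomorphisms
$$F:H^c(\mathrm{Sym}^wM)\xrightarrow{\ \cong\ }\pi_{2pw-c}B'_{pw}.\tag{4.2}$$
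So for $w\ge1$ the homotopy of $B'_{pw}$ lies in degrees $qw\le j\le2pw-2$.

**Lemma 4.3.** *As a ring, $\pi_*(H\otimes_KH)$ is $\mathbb F_2[e]$ for $p=2$, and $\Lambda(e)\otimes\mathbb F_p[b]$ for odd $p$. The class $e$ has degree 1 and weight 1. The class $b$ has degree $q$ and weight $p$.*

*Proof.* There is an exact sequence $0\to M\to U\otimes L\to L\to0$ whose middle term is contractible. Thus $|\overline{\mathrm{Sym}}(U\otimes L)|\simeq H$, and (4.1) gives $H\otimes_KH\simeq|\overline{\mathrm{Sym}}\,L|$.

The cosimplicial ring $\overline{\mathrm{Sym}}\,L$ is the cobar construction of the Hopf algebra $\mathbb F_p[t]/t^p$, with $t$ primitive of weight 1. The dual algebra is again truncated polynomial of height $p$. Its Ext algebra is polynomial on a class $e\in H^1$ of weight 1 if $p=2$. For odd $p$ it is $\Lambda(e)\otimes\mathbb F_p[b]$, with $b\in H^2$ of weight $p$. ∎

For $x\in\pi_dB_w$ with $w>0$, let $\langle x\rangle\in\pi_{d+1}(H\otimes_KH)_w$ be the bar suspension of the image of $x$ in $K$.

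**Lemma 4.4.** *The map $x\mapsto\langle x\rangle$ is an isomorphism $\pi_0B_1\to\mathbb F_p\{e\}$. For odd $p$ it is also an isomorphism $\pi_{q-1}B_p\to\mathbb F_p\{b\}$.*

*Proof.* The first claim holds because $(H\otimes_KH)_1=\Sigma K_1=\Sigma B_1$.

Let $p$ be odd. There is a cofibre sequence $B'_p\to B_p\to K_p$, and $B'_p\simeq\Sigma^qH$. So $\pi_{q-1}B_p\cong\pi_{q-1}K_p$.

By the bar filtration, the cofibre of $\Sigma K_p\to(H\otimes_KH)_p$ is built from the spectra
$$\Sigma^lK_{w_1}\otimes_H\dots\otimes_HK_{w_l}\simeq\Sigma^lH,\qquad 2\le l\le p,\quad 0<w_i<p .$$
Since $p<q$, this cofibre has no homotopy in degrees $q$ and $q+1$. ∎

Choose any nonzero $v\in\pi_0B_1$ and, for odd $p$, any nonzero $h\in\pi_{q-1}B_p$. Define
$$Z=B/\!/v\quad(p=2),\qquad Z=(B/\!/h)\otimes_BB/v\quad(p\text{ odd}).$$

**Proposition 4.5.** *The composite $B'\to B\to Z$ is an equivalence.*

*Proof.* Put $Z_K=Z\otimes_{B'}H\simeq Z\otimes_BK$. By Nakayama's lemma over $B'$, it suffices to show that the projection $Z_K\to H$ to weight zero is an equivalence. By Nakayama's lemma over $K$, it suffices to show that
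$$Z_K\otimes_KH\longrightarrow H\otimes_KH$$
is an equivalence. The classes $v$ and $h$ become zero in $H$.

For $p=2$, the source is the free $\mathbb E_1$-$H$-algebra on the cell attached along $v$. The map is a ring map, and it sends this cell to $\langle v\rangle$.

For odd $p$, the source has homotopy $\mathbb F_p[\xi]\otimes\mathbb F_p\{1,\epsilon\}$, where $\xi$ and $\epsilon$ are the cells attached along $h$ and $v$. The map is the product of the maps on the two tensor factors, and the first of these is a ring map. So it sends $\xi^j$ to $\pm\langle h\rangle^j$ and $\xi^j\epsilon$ to $\pm\langle h\rangle^j\langle v\rangle$.

In both cases Lemmas 4.3 and 4.4 show that the map is an equivalence. ∎

**Corollary 4.6.** *For odd $p$, we have $\pi_jA^w=0$ for all $w$ and all $0<j<q-1$.*

*Proof.* The cofibre of $B/v\to Z$ is $q$-connective. So is $Z_w\simeq B'_w$ for $w>0$. Hence $(B/v)_w$ is $(q-1)$-connective for $w>0$, and $v:\pi_jB_{w-1}\to\pi_jB_w$ is onto for $j<q-1$. Since $B_0=H$, induction gives $\pi_jB_w=0$ for $0<j<q-1$. Now apply (2.2). ∎

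## 5. An equivariant quotient

We lift $v$ and $h$ to equivariant classes that are norms. Killing norms will produce classes in the Tate construction.

Let $\gamma_0\in\pi_0S_{hG}$ be the class of a point. Its transfer to $\pi_0S$ is $|G|=p(p-1)$.

For odd $p$, let $\gamma_1\in\pi_{q-1}S_{hG}$ be the bottom cell of $\Sigma^\infty BG$. By the Kahn–Priddy theorem [KP], its transfer generates $\pi_{q-1}S=\mathbb F_p\{\alpha_1\}$.

Both classes have nonzero image in $\pi_*H_{hG}$. Recall that the transfer is the composite $S_{hG}\xrightarrow{\mathrm{Nm}}S^{hG}\to S$.

**Lemma 5.1.** *The class $\mathrm{Nm}(\gamma_0)$ lifts to a class $x_0\in\pi_0(A^1)^{hG}$. For odd $p$, the class $\mathrm{Nm}(\gamma_1)$ lifts to a class $x_1\in\pi_{q-1}(A^p)^{hG}$. Their images in $\pi_*B^{hG}$ come, under the canonical map $B\to B^{hG}$, from nonzero classes $v\in\pi_0B_1$ and $h\in\pi_{q-1}B_p$.*

*Proof.* The image of $\mathrm{Nm}(\gamma_0)$ in $\pi_0H^{hG}=\mathbb F_p$ is $|G|=0$, so $x_0$ exists. Its underlying class generates $\pi_0A^1=p\mathbb Z_p$. This group surjects onto $\pi_0B_1$, because $A^2$ is connective. So the underlying class has nonzero image $v\in\pi_0B_1$. Finally, $\pi_0B_1\to\pi_0B_1^{hG}$ is an isomorphism, because $B_1\simeq H$.

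Let $p$ be odd. The spectrum $A^0/A^p$ is concentrated in degree 0. Therefore $A^p\to S$ and $(A^p)^{hG}\to S^{hG}$ are isomorphisms on $\pi_{q-1}$. So $x_1$ exists, and its underlying class generates $\pi_{q-1}A^p$.

This group surjects onto $\pi_{q-1}B_p\cong\mathbb F_p$, because $\pi_{q-2}A^{p+1}=0$ by Corollary 4.6. So the underlying class has nonzero image $h$. The $H$-module $B_p$ has homotopy in degrees $\le q$, and $H^1(G;\mathbb F_p)=0$. Hence $\pi_{q-1}B_p\to\pi_{q-1}B_p^{hG}$ is an isomorphism. ∎

Regard $x_0$ and $x_1$ as equivariant module maps $\Sigma^{0,1}A\to A$ and $\Sigma^{q-1,p}A\to A$. In filtered $A$-modules with $G$-action, define
$$Y=Y'=A/\!/x_0\quad(p=2),\qquad Y'=A/\!/x_1,\quad Y=Y'\otimes_AA/x_0\quad(p\text{ odd}).$$
Thus $Y'$ is an $\mathbb E_1$-algebra, $Y$ is a left $Y'$-module, and there is an equivariant unit $A\to Y$. The action on $Y$ is the one given by this construction; it is not the trivial action.

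As an $A$-module, $Y$ has an increasing filtration that begins with $A$ and has layers $\Sigma^{d,w}A$, where
$$(d,w)=(j,j)\quad(p=2),\qquad (d,w)=(jq+i,\ jp+i)\quad(p\text{ odd}),\tag{5.2}$$
for $j\ge0$ and $i\in\{0,1\}$.

**Proposition 5.3.**

1. *The map $B\to\mathrm{gr}\,Y$ of $B$-modules with $G$-action is equivalent to $B\to Z$ with trivial actions. In particular, $\mathrm{gr}^nY\simeq B'_n$.*
2. *$Y$ is complete, and $\pi_kY^n=0$ whenever $n>\lambda k$.*
3. *The map $\pi_*(Y^0)^{tG}\to\pi_*(\mathrm{gr}^0Y)^{tG}=\pi_*H^{tG}$ is surjective.*

*Proof.* (1) The functor $\mathrm{gr}$ commutes with the quotient constructions. Apply Lemma 5.1 and Proposition 4.5.

(2) Each $A^n$ is connective, and (5.2) has only finitely many layers with $d$ below any given bound. So every $Y^n$ is connective. Moreover, $Y$ receives maps from complete objects whose cofibres are levelwise as highly connected as we wish. Hence $Y$ is complete.

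By (1) and (4.2), $\pi_k\mathrm{gr}^nY=0$ for $n>\lambda k$. For $n\ge0$ the claim follows from (2.2). For $n<0$ it follows from connectivity.

(3) Let $\gamma=\gamma_0$ if $p=2$, and $\gamma=\gamma_1$ if $p$ is odd. By construction, the image of $\gamma$ in $\pi_*(Y'^0)_{hG}$ has norm zero. So it equals $\partial z$ for some $z\in\pi_*(Y'^0)^{tG}$.

Let $\bar z\in\pi_*H^{tG}$ be the image of $z$. Then $\partial\bar z$ is the image of $\gamma$ in $\pi_*H_{hG}$, which is nonzero. The degree of $\bar z$ is 1 if $p=2$ and $q$ if $p$ is odd. So $\bar z$ is a unit.

The filtered spectrum $n\mapsto(Y^n)^{tG}$ is complete. Indeed, homotopy fixed points commute with limits, and the connectivity of $(Y^n)_{hG}$ tends to infinity by (2). Left multiplication by $z$ acts on the graded pieces as the unit $\bar z$, so it is an equivalence.

It follows that the image of $\pi_*(Y^0)^{tG}\to\pi_*H^{tG}$ is closed under multiplication by $\bar z^{\pm1}$. It contains 1, which proves (3) for $p=2$. For odd $p$, the norm of $\gamma_0$ vanishes in $(Y^0)^{hG}$. The argument that produced $\bar z$ then gives a nonzero class of degree 1 in the image, and (3) follows. ∎

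## 6. The Frobenius splitting

We use the Tate diagonal of [NS, §III.1]. The functor $X\mapsto(X^{\otimes p})^{tG}$ is exact. A natural transformation from the identity to an exact functor is specified by its value on the sphere. So the unit determines a natural map $X\to(X^{\otimes p})^{tG}$, which refines the usual Tate diagonal for $C_p$. On a suspension spectrum, the latter is induced by the diagonal of the space [NS, §IV.3].

For a filtered $\mathbb E_\infty$-ring $Q$, composing with multiplication gives maps
$$\varphi:Q^w\to((Q^w)^{\otimes p})^{tG}\to(Q^{pw})^{tG}.$$
They are natural in $w$ and $Q$, and $\varphi(1)=1$. They induce natural maps
$$\bar\varphi:\mathrm{gr}^wQ\to(Q^{pw}/Q^{pw+p})^{tG}\to(\mathrm{gr}^{pw}Q)^{tG}.$$

Take $Q=A$. Since $B_{pw}$ is a finite $H$-module,
$$\pi_*B_{pw}^{tG}=H^*(\mathrm{Sym}^{pw}M)\otimes\pi_*H^{tG}.$$

**Lemma 6.1.** *There is a unit $u_w\in\pi_{-qw}H^{tG}$ such that, for all $y\in H^c(\mathrm{Sym}^wM)$,*
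$$\bar\varphi(y)\equiv F(y)\otimes u_w\quad\text{modulo}\quad\bigoplus_{c'>c}H^{c'}(\mathrm{Sym}^{pw}M)\otimes\pi_*H^{tG}.$$

*Proof.* First take $Q=\tau_{\ge2\star}E^n$ and a class $y:S^{2w}\to Q^w$. Its $p$-th power gives an equivariant map
$$(S^{2w})^{\otimes p}\to\Sigma^{2pw}H(\pi_{2pw}E^n).$$
By the Thom isomorphism, this map is $y^p$ times the Thom class.

Restricting along the diagonal $S^{2w}\to(S^{2w})^{\otimes p}$ gives $\bar\varphi(y)=y^p\otimes u_w$. Here $u_w$ is the Euler class of $w$ copies of the reduced complex permutation representation. This formula may be checked on $C_p$, since restriction to $C_p$ is injective on Tate cohomology. There $u_w=((p-1)!\,t^{p-1})^w$, with $t$ a generator of $H^2(C_p;\mathbb F_p)$. So $u_w$ is a unit.

By naturality, the map $\bar\varphi$ for $A$ is the totalization of the maps
$$\Sigma^{2w}H(\mathrm{Sym}^wM^\bullet)\to\big(\Sigma^{2pw}H(\mathrm{Sym}^{pw}M^\bullet)\big)^{tG}.$$
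Here Tot commutes with the Tate construction because the normalized complex is bounded. Both Tot spectral sequences degenerate at $E_2$, and the Tot filtration is the filtration by $c$. We have just computed the map on $E_1$-terms to be $F\otimes u_w$. The lemma follows. ∎

**Theorem 6.2.** *For every $w\ge0$ there is an equivalence*
$$\bigoplus_{n\in D}\Sigma^n\,A^0/A^{w+1}\ \xrightarrow{\ \simeq\ }\ (Y^0/Y^{pw+1})^{tG}$$
*whose component for $n=0$ sends 1 to 1.*

*Proof.* By Proposition 5.3(3), for each $n\in D$ we may choose $\theta_n\in\pi_n(Y^0)^{tG}$ with nonzero image $\bar\theta_n\in\pi_nH^{tG}$. Take $\theta_0=1$. The composites
$$\Sigma^nA^j\xrightarrow{\ \varphi\ }\Sigma^n(A^{pj})^{tG}\xrightarrow{\ \cdot\,\theta_n\ }(Y^{pj})^{tG}$$
are compatible as $j$ varies. They assemble into a filtered map
$$\Theta:\bigoplus_{n\in D}\Sigma^nA^j\to(Y^{pj})^{tG}.$$

We have $\mathrm{gr}^mY=0$ for $p\nmid m$. So, by Proposition 5.3(1), the $j$-th graded piece of the target is $Z_{pj}^{tG}$, formed for the trivial action. On homotopy groups, $\mathrm{gr}^j\Theta$ is the map
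$$H^*(\mathrm{Sym}^jM)\otimes\pi_*H^{tG}\longrightarrow\pi_*Z_{pj}\otimes\pi_*H^{tG}$$
that sends $y\otimes\bar\theta_n$ to the image of $\bar\varphi(y)\,\bar\theta_n$.

Filter the source by the cohomological degree $c$. Filter the target by placing $\pi_{2pj-c}Z_{pj}$ in filtration $c$. Both filtrations are finite. By Lemma 6.1, the map preserves them. On their associated graded groups it is the tensor product of multiplication by $u_j$ with
$$H^c(\mathrm{Sym}^jM)\xrightarrow{\ F\ }\pi_{2pj-c}B'_{pj}\longrightarrow\pi_{2pj-c}Z_{pj}.$$
This composite is an isomorphism by (4.2) and Proposition 4.5.

Thus $\mathrm{gr}^j\Theta$ is an equivalence for every $j$. Hence $\Theta$ is an equivalence modulo filtration $w+1$. Finally, $Y^0/Y^{pw+p}\simeq Y^0/Y^{pw+1}$. ∎

**Theorem 6.3.** *If $0\ne\alpha\in\pi_kS$ and $k>0$, then $|R(\alpha)|\le2p\,w(\alpha)-2$.*

*Proof.* Put $w=w(\alpha)\ge1$ and $X=Y^0/Y^{pw+1}$. By the definition of weight, $\alpha\cdot1\ne0$ in $\pi_k(A^0/A^{w+1})$. Since $k>0$, the class $\alpha$ comes from the uncompleted sphere, so every map of spectra commutes with multiplication by $\alpha$. Theorem 6.2 now gives $\alpha\cdot1\ne0$ in $\pi_kX^{tG}$.

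By Proposition 5.3(1) and (4.2), the homotopy of $X$ lies in degrees $\le2pw-2$. So the equivariant unit $S\to X$ factors equivariantly through $\tau_{\le2pw-2}S$. Hence $\alpha$ is nonzero in $\pi_k(\tau_{\le2pw-2}S)^{tG}$. Apply Lemma 2.1. ∎

## 7. Bounding the weight: proof of Theorem A

We now forget the $G$-action. In this section, tensor products of unfiltered spectra are taken over $S$, and $MU$ means its base change to $S$.

For an $S$-algebra $T$, let $I_T$ be the fibre of the unit $S\to T$. The *$T$-Adams filtration* $s_T(x)$ of $x\in\pi_kX$ is the supremum of the $s$ such that $x$ lifts to $I_T^{\otimes s}\otimes X$. Thus $s_H$ is the usual Adams filtration.

**Proposition 7.1.** *Suppose the unit $S\to T$ extends to an $S$-module map $Y^0\to T$. Then $w(\alpha)\le\lambda k+s_T(\alpha)$ for every nonzero $\alpha\in\pi_kS$.*

*Proof.* Let $J$ be the fibre of $A\to Y$. By (5.2) and the inequality $\lambda\le1$, the module $J$ is built from layers $\Sigma^{d,w}A$ with $w\le\lambda d+1$. Therefore $Y\otimes_AJ^{\otimes_Aj}$ is built from layers $\Sigma^{d,w}Y$ with $w\le\lambda d+j$. Proposition 5.3(2) gives
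$$\pi_k\big(Y\otimes_AJ^{\otimes_Aj}\big)^n=0\qquad\text{for }n>\lambda k+j .$$

Suppose $\alpha$ lifts to $\pi_kA^n$ with $n>\lambda k+s$. Use the fibre sequences
$$J^{\otimes_A(j+1)}\to J^{\otimes_Aj}\to Y\otimes_AJ^{\otimes_Aj},\qquad j=0,\dots,s .$$
Every obstruction group vanishes, so $\alpha$ lifts to $\pi_k(J^{\otimes_A(s+1)})^n$. It therefore lifts to $(J^0)^{\otimes(s+1)}$. By hypothesis, $J^0\to S$ factors through $I_T$. Hence $s_T(\alpha)\ge s+1$. ∎

Since $2p\lambda=p^2/(p-1)$, Theorem 6.3 gives, for every such $T$,
$$|R(\alpha)|\le\frac{p^2}{p-1}\,k+2p\,s_T(\alpha)-2.\tag{7.2}$$

**Proof of A(1).** Take $T=H=\mathrm{gr}^0Y$ in (7.2). ∎

**Proof of A(2).** The vanishing lines of Adams [Ad] and Liulevicius [Li] imply that a nonzero class of Adams filtration $s$ in a stem $k>0$ satisfies $qs\le k+3$. Hence
$$2ps-2\le\frac p{p-1}(k+3)-2\le\frac p{p-1}\,k+4 .$$
Substitute this in A(1). ∎

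**Proof of A(3).** We use three known results.

- **(a)** The Hopkins–Smith form of the nilpotence theorem; see [Ma, §3] and [BHS, Appendix B]. There is a function $f(k)=o(k)$ with the following property. For every connective $p$-local spectrum $X$ of finite type, each class in $\pi_kX$ of $MU$-Adams filtration at least $f(k)$ is zero.
- **(b)** Burklund's theorem [Bu, Theorem 1.1]. There is a function $m(k)=o(k)$ such that $p^{m(k)}\pi_kS=0$ for $k>0$.
- **(c)** The spectrum $MU/p$ admits an $\mathbb E_1$-ring structure extending its unit [An].

Let $T=MU/p$. As a spectrum, $Y^0$ is $S/\!/2$ for $p=2$, and $(S/\!/\alpha_1)\otimes S/p$ for odd $p$. The classes $p$ and $\alpha_1$ vanish in $\pi_*T$. So the unit of $T$ extends over $Y^0$, and (7.2) applies. It remains to show that $s_T(\alpha)=o(k)$, uniformly in $\alpha\ne0$.

Write $f=f(k)$ and $m=m(k)$, which we may take to be positive integers. Consider
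$$X=(S/I_{MU}^{\otimes f})\otimes S/p^m .$$
The first factor has a filtration with $f$ layers $MU\otimes I_{MU}^{\otimes i}$. The second has a filtration with $m$ layers $S/p$. The product filtration on $X$ has $f+m-1$ layers, and each is a $T$-module.

For a $T$-module $V$ the map $I_T\otimes V\to V$ is null. By induction on the number of layers, $I_T^{\otimes(f+m-1)}\otimes X\to X$ is null.

Suppose $s_T(\alpha)\ge f+m-1$. Then $\alpha$ maps to zero in $\pi_kX$. So its image in $\pi_k(S/p^m)$ has $MU$-Adams filtration at least $f$, and vanishes by (a). Thus $\alpha\in p^m\pi_kS$, which is zero by (b).

Every nonzero $\alpha$ therefore satisfies $s_T(\alpha)\le f(k)+m(k)-2=o(k)$. ∎

## 8. Proof of Theorem B

This section is independent of §§3–7. We work with genuine 2-local $C_2$-spectra. Let $\rho=1+\sigma$, let $a\in\pi^{C_2}_{-\sigma}$ be the Euler class, and let $\Phi$ denote geometric fixed points, so that $\Phi(a)=1$. We use the following results.

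**(d)** Bruner–Greenlees [BG]. For $0\neq\alpha\in\pi_kS$ one has $|R(\alpha)|=k+n$, where $n$ is the largest integer such that $\alpha=\Phi(g)$ for some $g\in\pi^{C_2}_{k+n\sigma}S^0$.

**(e)** Hu–Kriz [HK]. One has $\Phi BP\mathbb R\simeq H\mathbb F_2$. The spectrum $BP\mathbb R\otimes BP\mathbb R$ is a sum of spectra $\Sigma^{i\rho}BP\mathbb R$, with the unit as one summand.

**(f)** Hu–Kriz [HK], in the form given in [GMe, Appendix]. The ring $\pi^{C_2}_\star BP\mathbb R$ is generated over $\mathbb Z_{(2)}$ by $a$ and by classes $\bar v_m(l)$, for $m\ge0$ and $l\in\mathbb Z$. Modulo $\mathbb Z\rho$, their degrees are
$$|a|\equiv1,\qquad|\bar v_m(l)|\equiv2^{m+2}l .$$
They satisfy the relations
$$a^{2^{m+1}-1}\bar v_m(l)=0,\qquad \bar v_i(j)\,\bar v_m(l)=\bar v_i(0)\,\bar v_m(2^{i-m}j+l)\quad(i\ge m).$$

**Lemma 8.1.** *If $c-1\in\{0,1,2,4,8,\dots\}$, then $\pi^{C_2}_{r\rho-c}BP\mathbb R=0$ for all $r\in\mathbb Z$.*

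*Proof.* By (f), the coefficient ring is spanned by the powers of $a$ and by the monomials
$$a^i\,\bar v_m(-l)\cdot\big(\text{a product of classes }\bar v_j(0)\big),\qquad 0\le i\le2^{m+1}-2 .$$
A power of $a$ has degree $r\rho-c$ with $c\le0$. A monomial of the second kind has $c=2^{m+2}l-i$. If this is positive, then $l\ge1$ and
$$2^{m+1}(2l-1)<c-1<2^{m+1}\cdot2l .$$
So $c-1$ exceeds $2^{m+1}$ and is not a multiple of it. It is therefore neither zero nor a power of 2. ∎

*Proof of Theorem B.* Let $I$ be the fibre of $S^0\to BP\mathbb R$. By (e), the spectra $\Phi(I^{\otimes j})$ form the mod 2 Adams tower of the sphere. Also by (e), $BP\mathbb R\otimes I^{\otimes j}$ is a sum of spectra $\Sigma^{i\rho-j}BP\mathbb R$.

Since $k>0$, we have $s\ge1$. Define
$$c_j=2^{s-1-j}+1\quad(0\le j<s),\qquad c_s=1,\qquad n_j=k+j+c_j .$$
The $c_j$ decrease strictly, so $n_0\ge n_1\ge\dots\ge n_s$. We have $k+n_j\sigma+j=n_j\rho-c_j$. Lemma 8.1 therefore gives
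$$\pi^{C_2}_{k+n_j\sigma}\big(BP\mathbb R\otimes I^{\otimes j}\big)=0\qquad(0\le j\le s).\tag{8.2}$$

Suppose $|R(\alpha)|>2k+2^{s-1}$. By (d), after multiplying by a power of $a$, we have $\alpha=\Phi(g_0)$ for some $g_0\in\pi^{C_2}_{k+n_0\sigma}S^0$.

Suppose given $g_j\in\pi^{C_2}_{k+n_j\sigma}I^{\otimes j}$ such that $\Phi(g_j)$ lifts $\alpha$. By (8.2), $g_j$ lifts to $I^{\otimes(j+1)}$. If $j<s$, multiply this lift by $a^{n_j-n_{j+1}}$ to obtain $g_{j+1}$. Then $\Phi(g_{j+1})$ again lifts $\alpha$.

At $j=s$ we find that $\alpha$ lifts to $\Phi(I^{\otimes(s+1)})$. This contradicts the assumption that $\alpha$ has Adams filtration $s$. ∎

Theorems B and 6.3 restrict what remains of the Bredon–Löffler conjecture. A counterexample in stem $k$ must have Adams filtration greater than $1+\log_2k$ and weight greater than $(3k+2)/4$.

## References

- [Ad] J. F. Adams, *A periodicity theorem in homological algebra*, Proc. Cambridge Philos. Soc. 62 (1966).
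- [An] V. Angeltveit, *Topological Hochschild homology and cohomology of $A_\infty$ ring spectra*, Geom. Topol. 12 (2008).
- [Be] M. Behrens, *Some root invariants at the prime 2*, Geom. Topol. Monogr. 10 (2007).
- [Bö] M. Bökstedt, *The topological Hochschild homology of $\mathbb Z$ and $\mathbb Z/p$*, Bielefeld preprint (1985).
- [Br] G. E. Bredon, *Equivariant stable stems*, Bull. Amer. Math. Soc. 73 (1967).
- [Bru] R. R. Bruner, *Some remarks on the root invariant*, Fields Inst. Commun. 19 (1998).
- [BG] R. R. Bruner and J. P. C. Greenlees, *The Bredon–Löffler conjecture*, Experiment. Math. 4 (1995).
- [Bu] R. Burklund, *How big are the stable homotopy groups of spheres?*, arXiv:2203.00670.
- [BHS] R. Burklund, J. Hahn and A. Senger, *On the boundaries of highly connected, almost closed manifolds*, Acta Math. 231 (2023).
- [GMa] J. P. C. Greenlees and J. P. May, *Generalized Tate cohomology*, Mem. Amer. Math. Soc. 113 (1995).
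- [GMe] J. P. C. Greenlees and L. Meier, *Gorenstein duality for Real spectra*, Algebr. Geom. Topol. 17 (2017).
- [Gu] J. H. C. Gunawardena, *Segal's conjecture for cyclic groups of (odd) prime order*, J. T. Knight Prize Essay, Cambridge (1980).
- [HRW] J. Hahn, A. Raksit and D. Wilson, *A motivic filtration on the topological cyclic homology of commutative ring spectra*, arXiv:2206.11208.
- [HW1] J. Hahn and D. Wilson, *Real topological Hochschild homology and the Segal conjecture*, Adv. Math. 387 (2021).
- [HW2] J. Hahn and D. Wilson, *Redshift and multiplication for truncated Brown–Peterson spectra*, Ann. of Math. 196 (2022).
- [HLSX] M. J. Hopkins, J. Lin, X. D. Shi and Z. Xu, *Intersection forms of spin 4-manifolds and the Pin(2)-equivariant Mahowald invariant*, arXiv:1812.04052.
- [HK] P. Hu and I. Kriz, *Real-oriented homotopy theory and an analogue of the Adams–Novikov spectral sequence*, Topology 40 (2001).
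- [J] J. D. S. Jones, *Root invariants, cup-r-products and the Kahn–Priddy theorem*, Bull. London Math. Soc. 17 (1985).
- [KP] D. S. Kahn and S. B. Priddy, *Applications of the transfer to stable homotopy theory*, Bull. Amer. Math. Soc. 78 (1972).
- [La] P. S. Landweber, *On equivariant maps between spheres with involutions*, Ann. of Math. 89 (1969).
- [Lin] W. H. Lin, *On conjectures of Mahowald, Segal and Sullivan*, Math. Proc. Cambridge Philos. Soc. 87 (1980).
- [Li] A. Liulevicius, *Zeroes of the cohomology of the Steenrod algebra*, Proc. Amer. Math. Soc. 14 (1963).
- [MR] M. E. Mahowald and D. C. Ravenel, *The root invariant in homotopy theory*, Topology 32 (1993).
- [Ma] A. Mathew, *Examples of descent up to nilpotence*, arXiv:1701.01528.
- [Mu] J. Mukai, *Determination of the order of the P-image by Toda brackets*, Geom. Topol. Monogr. 13 (2008).
- [Ni] T. Nikolaus, *A short proof of the Segal conjecture for $C_p$*, arXiv:2610.39440.
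- [NS] T. Nikolaus and P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [Sa] H. Sadofsky, *The root invariant and $v_1$-periodic families*, Topology 31 (1992).
- [ZZ] K. Zhang and D. Zhang, *Computations of classical Mahowald invariants at prime 2*, arXiv:2510.05062.
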